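\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\bA}{\mathbb A}
\newcommand{\co}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}\newcommand{\cK}{\mathcal K}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}\newcommand{\fs}{\mathfrak s}\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}\newcommand{\ff}{\mathfrak f}\newcommand{\fa}{\mathfrak a}
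\newcommand{\fq}{\mathfrak q}\newcommand{\fx}{\mathfrak x}\newcommand{\fX}{\mathfrak X}
\newcommand{\se}{\mathsf e}\newcommand{\sff}{\mathsf f}\newcommand{\sh}{\mathsf h}
\newcommand{\bE}{\mathbf E}\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\U}{\mathrm U}\newcommand{\an}{\mathrm{an}}\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Companion constituents of infinite slope in the locally analytic socle for $\GL_4(L)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $L\neq\Q_p$ be an unramified extension of $\Q_p$. We show that the locally analytic socle of a generic crystalline Hecke eigenspace for $\GL_4(L)$ can be strictly larger than the sum of Breuil's companion constituents. For an explicit class of Hodge filtrations it contains irreducible representations whose Jacquet--Emerton module vanishes, and which are therefore invisible on the eigenvariety. They come from a companion map on parabolic Jacquet modules, built from Fontaine's operator.
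\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper shows that the companion points on the eigenvariety do not account for the whole locally analytic socle of a crystalline Hecke eigenspace.

\subsection*{The locally analytic socle in the crystalline case}
Let $\rho$ be an $n$-dimensional Galois representation attached to a classical form on a definite unitary group, and let $\Pi(\rho)$ be its eigenspace in the completed cohomology, a Banach representation of $\GL_n(L)$. Suppose that $\rho_L:=\rho|_{\Gal_L}$ is crystalline and \emph{generic}: no ratio of two Frobenius eigenvalues equals $1$ or the cardinality of the residue field. Breuil \cite{Br2} attached to $\rho_L$ a finite list of irreducible subquotients of locally analytic principal series, the \emph{companion constituents}. He conjectured that among such subquotients they are the ones which embed in $\Pi(\rho)^{\an}$. Under the Taylor--Wiles hypotheses this was proved by Ding \cite{Di} for $n=2$, and by Breuil--Hellmann--Schraen \cite{BHS3} for all $n$.

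Breuil's list is often called the locally analytic socle (see \cite[\S1]{BH}). However, the conjecture only concerns subquotients of principal series, and the proofs only see representations with non-zero Jacquet--Emerton module $J_B$.

\begin{question}\label{ques}
Is every irreducible closed subrepresentation of $\Pi(\rho)^{\an}$ a companion constituent?
\end{question}

For the representations of $\GL_2(\Q_p)$ given by the $p$-adic Langlands correspondence the answer is yes \cite{Co}. In higher rank, the larger subrepresentations found in \cite{BH}, \cite{BD} are still built from principal series. We show that in general the answer is no.

\subsection*{Main results}
Let $F/F^+$ be a CM extension. Suppose that $d:=[F^+:\Q]\geq2$ and that $p$ is inert in $F^+$ and splits in $F/F^+$. Thus $L:=F^+_p$ is unramified of degree $d$. Let $E/\Q_p$ be finite and large enough, and put $\Sigma:=\Hom(L,E)$. Fix a definite unitary group in four variables for $F/F^+$ and a tame level $U^p$. Let $\rho:\Gal_F\to\GL_4(E)$ come from a classical form of tame level $U^p$, and put $\Pi(\rho):=\widehat S(U^p,E)[\fm_\rho]$. The cyclotomic character $\varepsilon$ has weight $1$.

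\begin{hypothesis}\label{hyp}
\textup{(1) (Taylor--Wiles.)} We have $p>2$ and $\zeta_p\notin F$. At all finite places $F/F^+$ is unramified and the unitary group is quasi-split. The level $U^p$ is sufficiently small, and hyperspecial at inert places. The group $\overline\rho(\Gal_{F(\zeta_p)})$ is adequate.

\textup{(2)} The representation $\rho_L=\chi_-\oplus r\oplus\chi_+$ is generic crystalline. At every embedding, $\chi_-$ has weight $-3$, $r$ has weights $-1,-2$, and $\chi_+$ has weight $0$. No Hodge line of $r$ is a Frobenius eigenline.
\end{hypothesis}

\begin{theorem}\label{thm:main}
Under Hypothesis \ref{hyp}, $\Pi(\rho)^{\an}$ contains at least $2^d-2$ pairwise non-isomorphic, topologically irreducible closed subrepresentations $V$ with $J_B(V)=0$. None of them is a companion constituent.
\end{theorem}

Examples satisfying Hypothesis \ref{hyp} are constructed in Proposition \ref{prop:ex}, so the negative answer to Question \ref{ques} is unconditional. There is no conflict with Breuil's conjecture as he formulated it. We do not determine the whole socle, and we do not treat other weights or ramified $L$.

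To describe the representations $V$, let $P=MN$ be the standard parabolic subgroup of $G:=\GL_4(L)$ with $M=L^\times\times H\times L^\times$, $H=\GL_2(L)$. Let $\pi$ be the space of locally analytic vectors in the eigenspace of $\Ord_P\Pi(\rho)$ which corresponds to the flag $\chi_-\subset\chi_-\oplus r$. Let $\pi^\sigma\subset\pi$ be the subspace killed by the copy of $\mathfrak{sl}_2$ at $\sigma$, and put
\[\pi^c:=\pi\Big/\sum_{\sigma\in\Sigma}\pi^\sigma .\]
For a partition $\Sigma=\Sigma_1\sqcup\Sigma_2$, define a character of $M$ by
\[\eta(a,g,b)=\prod_{\sigma\in\Sigma_1}\sigma(b^{-2}\det g)\prod_{\sigma\in\Sigma_2}\sigma(a^2\det g^{-1}).\]

\begin{theorem}\label{thm:comp}
For every partition there is a continuous $M$-equivariant injection $\pi^c\otimes\eta\delta_P\hookrightarrow J_P(\Pi(\rho)^{\an})$, which is balanced in the sense of \cite{Em2}.
\end{theorem}

\begin{theorem}\label{thm:ss}
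The representation $\pi^c$ contains an irreducible closed subrepresentation $X$ with $J_{B\cap M}(X)=0$.
\end{theorem}

If $\Sigma_1$ and $\Sigma_2$ are non-empty, Emerton's subrepresentation $V=I_{\overline P}^G(X\otimes\eta)$ of the parabolic induction is irreducible, and this gives Theorem \ref{thm:main}. For $\GL_2(L)$, constituents outside the principal series are expected to occur above the socle (see \cite{Br1}). Theorem \ref{thm:comp} removes what lies below them.

\subsection*{Strategy of the proof}
The starting point is Ding's observation \cite{Di} that companion points measure the difference between partially Hodge--Tate and partially de Rham families. In the local model of \cite{BHS3} this difference is expressed by an equation $s=x\nu$. Here $s$ is a variation of Sen weights, $\nu$ is Fontaine's operator, and $x=0$ is the critical locus. On $s=0$ there is a surjective theta operator whose kernel is killed by $\nu$. So $\nu\circ\theta^{-1}$ is well defined, and it sends eigenvectors to eigenvectors. The link between Fontaine's operator and theta operators is also central in Pan's work \cite{Pan}.

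We apply this construction to parabolic Jacquet modules, for a pair of weights with a third weight between them. The resulting map kills $\pi^\sigma$, and the main difficulty is to show that it kills nothing else. We do not know that classical vectors are dense in a parabolic Jacquet module, so the equation $s=x\nu$ is not available there. We prove a first-order consequence of it by a density argument on the \emph{target} of $\theta$, which is ordinary (Proposition \ref{prop:star}). This turns out to be enough (\S\ref{sec:comp}).

For Theorem \ref{thm:ss} we prove that the patched ordinary part is flat near $\rho$. We use miracle flatness as in \cite{GN}, and a dimension bound which follows Sorgdrager's method \cite{So}. We then construct a map from $\pi^c$ to a sum of principal series which is injective on finite slope vectors. Lie algebra cohomology shows that its kernel is non-zero (\S\ref{sec:ord}). The general results on locally analytic representations that we need are proved in the appendix.

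\section{Deformations of $\rho_L$}\label{sec:gal}

Put $h_i:=1-i$. Let $\fX$ be a reduced rigid space carrying a family of representations of $\Gal_L$, with $(\varphi,\Gamma)$-module $D$. Let $\rho\in\fX(E)$ be a point with fibre $\rho_L$, whose completed local ring $(R,\fm)$ is formally smooth over the deformation functor of $\rho_L$.

\subsection{Fontaine's operator}
Fix $\sigma\in\Sigma$. Over an artinian quotient of $R$, the $\sigma$-component of $D_{\mathrm{dif}}^+$ has a basis $(t^{h_j}e_j)_{1\le j\le4}$ such that
\[\nabla e_j=\sum_{i\geq j}\nu_{ij}e_i,\]
with $\nu_{ij}$ in the maximal ideal. It comes from a basis of $D_{\mathrm{pdR}}$ adapted to the Hodge filtration \cite[\S3.1--3.2]{BHS3}. Compatible choices give $\nu_{ij}\in\fm$. Put
\[s_i:=\nu_{ii},\quad s_{ij}:=s_i-s_j,\quad v:=\nu_{21},\quad u:=\nu_{32},\quad w:=\nu_{31},\quad \Delta:=uv+ws_{32}.\]
The Sen weights are the $h_i+s_i$. When $\sigma$ varies we write $u_\sigma$ for $u$, and $s_\sigma$ for $s_{23}$. Let $O$ be the quotient of $R$ over which the flag $\chi_-\subset\chi_-\oplus r$ deforms.

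\begin{lemma}\label{lem:reg}
The ring $R$ is regular, and the $\nu_{ij}$, for all $\sigma$, are part of a regular system of parameters. The ring $O$ is regular of dimension $\dim R-5d$, and the $s_\sigma,u_\sigma$ are part of a regular system of parameters of $O$.
\end{lemma}
\begin{proof}
By genericity, $H^2=0$ and $H^1_g=H^1_f$ for every summand of $\ad\rho_L$. The common kernel of the $10d$ linear forms $\nu_{ij}$ on $H^1(\ad\rho_L)$ is $H^1_g$, which has codimension $10d$. The same argument applies to $r$. Let $\mathfrak p\subset\ad\rho_L$ be the stabilizer of the flag. Then $H^2(\mathfrak p)=H^0(\ad\rho_L/\mathfrak p)=0$ and $\dim H^1(\ad\rho_L/\mathfrak p)=5d$. As $H^1(\mathfrak p)\supset H^1(\ad r)$, the lemma follows.
\end{proof}

For $k\ge1$, let $\fX_k\subset\fX$ be the reduced closed subspace where $\nabla$ has an eigenspace of rank at least $2$ on the $\sigma$-component of $D^+_{\mathrm{dif}}/t^{k+1}$. It contains the crystalline points with two $\sigma$-weights differing by $k$.

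\begin{lemma}\label{lem:locus}
Let $(i,j,\nu)$ be $(1,2,v)$, $(2,3,u)$ or $(1,3,\Delta)$. Let $\zeta$ be the product of the $s_{lm}$ with $l<m$ and $(l,m)\ne(i,j)$. The ideal of $\fX_{j-i}$ in $R$ contains $\zeta\nu$, and is contained in the prime ideal $(s_{ij},\nu)$.
\end{lemma}
\begin{proof}
Put $k=j-i$, and decompose $D^+_{\mathrm{dif}}/t^{k+1}$ over $R$ according to the eigenvalues of $\nabla$ modulo $\fm$. On each summand, $\nabla$ is an integer plus the submatrix of $(\nu_{lm})$ on at most $k+1$ consecutive indices. The interval $[i,j]$ occurs. Where $\zeta\neq0$, an eigenspace of rank $2$ can only come from this interval, and it exists exactly when $s_{ij}=\nu=0$. The ideal $(s_{ij},\nu)$ is prime by Lemma \ref{lem:reg}.
\end{proof}

\subsection{Quotients of rank one}
Let $\mathcal T$ be the character space of $L^\times$. For $j=1,2,3$, let $A_j$ be the completed local ring of $\fX\times\mathcal T$ at $(\rho,\chi_+\sigma^{1-j})$. We identify these rings by twisting. By genericity, $\Hom(D,\cR(\delta))$ is a line at this point. By \cite[\S4.4]{KPX}, the cohomology of $D^\vee(\delta)$ is therefore computed by a minimal complex $A_j\to A_j^a\to\cdots$. Let $R_j$ be the quotient of $A_j$ by the entries of the first differential. It is the largest quotient over which the non-zero map $D\to\cR(\delta)$ lifts.

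\begin{lemma}\label{lem:x}
There are $x_2,x_3\in\ker(A_1\to R_1)$ with the following property. Let $\mathfrak Y\subset\fX\times\mathcal T$ be reduced and closed. Suppose that on a Zariski-dense subset of $\mathfrak Y$ we have $\Hom(D,\cR(\delta))\ne0$ and the $\sigma$-weight of $\delta$ is a Sen weight. Then the quotient of $A_j$ defined by $\mathfrak Y$ is a quotient of $R_j$, and in it
\[x_2v=s_{21}\ \text{ and }\ x_3=0\quad(j=2),\qquad\qquad x_3\Delta=s_{31}s_{32}\quad(j=3).\]
\end{lemma}
\begin{proof}
Both conditions are closed. So the first differential vanishes at every nearby point of $\mathfrak Y$, hence on $\mathfrak Y$. Over $R_j$, write the $\sigma$-weight of $\delta$ as $h_j+c$. The universal map sends $e_i$ to $x_it^{-h_j}e$, where $e$ is a basis of $D^+_{\mathrm{dif}}(\cR(\delta))$, and we can normalize $x_1=1$. Integrality gives $x_i=0$ for $i>j$. Compatibility with $\nabla$ gives $\sum_ix_i\nu_{il}=cx_l$ for all $l$.

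The inclusions $\cR(\delta)\subset\cR(\delta\sigma^{-1})$ give surjections $R_3\to R_2\to R_1$ which respect the $x_i$. Take for $x_2,x_3$ any lifts from $R_3$. On $\mathfrak Y$ we have $c=s_j$. For $j=2$ the equation $l=1$ is the assertion. For $j=3$ the equations $l=1,2$ read $s_{31}=x_2v+x_3w$ and $x_2s_{32}=x_3u$, and the assertion follows.
\end{proof}

\section{The patched representation}

\subsection{Setup and notation}\label{sec:setup}
Let $K:=\GL_4(\co_L)$, with first congruence subgroup $K_1$. For a closed subgroup $C\subset G$ put $C^0:=C\cap K$. Let $B=TN_B$ be the upper triangular subgroup, and $Q$ the standard parabolic subgroup of type $(3,1)$. Write $\fg=\prod_\sigma\fg_\sigma$ for the Lie algebra of $G$ over $E$, $\fn=\prod\fn_\sigma$ for that of $N$, and $\fs=\prod\fs_\sigma$ for that of $\SL_2(L)\subset H$. The first and last diagonal matrix units of $\fg_\sigma$ are denoted by $z_1,z_4$. The span of the off-diagonal matrix units in its first row is denoted by $\fn'$.

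We write $V[\fq]$ for the vectors killed by $\fq$, and $V\{\fq\}$ for those killed by a power of $\fq$. For $J\subset\Sigma$, $V^J$ is the subspace killed by the $\fs_\sigma$, $\sigma\in J$, and $V^{\sm}:=V^\Sigma$. If $P'=M'N'$ is a standard parabolic subgroup, the contracting monoid $M'^+$ acts on $V^{N'^0}$ by the unnormalized Hecke operators $U_m$. We view finite slope generalized eigenvectors as elements of $V^{N'^0}$. The \emph{parameter} $(\delta_1,\dots,\delta_4)$ of a character of $T^+$ is its product with $(1,\varepsilon^{-1},\varepsilon^{-2},\varepsilon^{-3})$.

Let $\Pi_\infty$ be the patched representation of \cite{CEGGPS}, \cite[\S3.2]{BHS1}. It carries an action of $R_\infty$, which is an algebra over $\co_E[[\Z_p^m]]$. Put $\fX:=(\mathrm{Spf}\,R_\infty)^{\mathrm{rig}}$. Since $\rho$ is generic away from $p$, we are in the situation of \S\ref{sec:gal}. We have $\dim R=m+10d$ and $\Pi_\infty[\fm]=\Pi(\rho)$. Analytic vectors are taken for $\Z_p^m\times G$, and $\co(\fX)$ acts on them.

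Call a Banach representation of a compact group $\Z_p^m\times C$ \emph{cofree} if it is a summand of a finite sum of copies of the continuous functions. Its analytic vectors are then an injective module over the enveloping algebra of $C$ (see \cite[\S5.2]{BHS3}). We use the following known facts.

\begin{itemize}
\item[(P1)] $\Pi_\infty$ is cofree over $\Z_p^m\times K$ \cite[Thm.~3.5]{BHS1}.
\item[(P2)] On $K$-algebraic vectors, $R_\infty$ acts through its reduced crystalline quotient of the corresponding weight \cite[Lem.~4.17]{CEGGPS}. By density, the centre of $\U(\fg_\sigma)$ acts through the Sen polynomial (see also \cite{DPS}), and the centre of $G$ acts through a fixed twist of the determinant.
\item[(P3)] The support $X_p$ of $J_B(\Pi_\infty^{\an})'$ is reduced. At each of its points there are non-zero maps $\cR(\delta_1)\to D$ and $D\to\cR(\delta_4)$, and the weights of the $\delta_i$ are the Sen weights. At a point above $\rho$, its completed local ring is a quotient of $R$. If $\delta$ is the parameter of a triangulation of $\rho_L$, the triangulation deforms over this ring. See \cite[\S2.2, \S3]{BHS1}, \cite[\S3.7]{BHS3}.
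\item[(P4)] Let $\alpha,\beta$ be the Frobenius eigenvalues of $r$. There are exactly two points of $X_p$ above $\rho$ with $(\delta_1,\delta_4)=(\chi_-,\chi_+)$. Their parameters $\delta^\alpha,\delta^\beta$ come from the two triangulations of $r$, and have weights $(h_4,h_2,h_3,h_1)$ \cite[Thms.~4.2.3, 5.3.3]{BHS3}.
\end{itemize}

The ordinary part $\Ord_{P'}\Pi_\infty$ is the image of the projector $\lim U_z^{n!}$ on $\Pi_\infty^{N'^0}$, for $z$ central in $M'$ and strictly contracting. It is admissible by \cite[Thm.~3.3.3]{Em3} and Nakayama's lemma, hence cofree over $\Z_p^m\times M'^0$. By the adjunction \cite[Thm.~4.4.6]{Em3}, its analytic vectors form a topological direct summand of $(\Pi_\infty^{\an})^{N'^0}$. Iwahori--Hecke operators are invertible, so we have:
\begin{itemize}
\item[(P5)] A $\Z_p^m$-finite highest weight vector of $\Ord_{P'}\Pi_\infty$ which is algebraic under the Iwahori subgroup of $M'$ is a sum of generalized eigenvectors in $J_B(\Pi_\infty^{\an})$.
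\end{itemize}
The translates of these vectors under the enveloping algebra of $M'$ span a dense subspace of $(\Ord_{P'}\Pi_\infty)^{\an}$, because polynomials are dense in the locally analytic functions.

Let $\fx$ be the ideal generated by the $4\times4$ minors of the matrix obtained by juxtaposing the matrices $\rho^{\mathrm{univ}}(g)-\delta_4(g)$, for $g$ in the Weil group. After clearing denominators, these are polynomials over $R_\infty$ in Hecke operators. They vanish on the reduced open subspace $|\delta_4(p)|=1$ of $X_p$. By (P5), \emph{$\fx$ kills $\Ord_Q\Pi_\infty$}. Moreover $A_1/\fx A_1=R_1$, so $x_2,x_3\in\fx A_1$.

\subsection{Theta operators}\label{sec:theta}
Fix $\sigma$. Let $\fg'\subset\fg_\sigma$ be the copy of $\mathfrak{sl}_3$ in the last three coordinates, with matrix units $E_{ij}$, $1\le i,j\le3$. Let $\fl\supset\fs_\sigma$ be its Levi subalgebra of type $(2,1)$. Put $\fu:=\langle E_{13},E_{23}\rangle$ and $y_j:=E_{3j}$. For a weight $\mu$ put $(a,b,c)=(\mu_1,\mu_2-1,\mu_3-2)$. Then
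\[\Phi_k:=(a-c-k)(b-c-k)\]
defines an element of the centre $\mathrm Z(\fl)$ of $\U(\fl)$. The ideal $(\Phi_1,\Phi_2)$ is the kernel of the trivial character. Let $\U_0:=\U(\fl)/(\Phi_1,\Phi_2)$. This is a domain, and its only non-trivial two-sided ideal is the augmentation ideal $I_0$. For $k=1,2$ consider the $(\fg',\fl)$-bimodules
\[Y_k:=\U(\fg')/\U(\fg')(\fu,\Phi_k)=E[y_1,y_2]\otimes\U(\fl)/\Phi_k,\qquad Y_0:=E[y_1,y_2]\otimes\U_0 .\]
Let $I_k\subset\U(\fg')$ be the common annihilator of the finite-dimensional simple modules with $\mu_2-\mu_3=k-1$.

Let $\cZ$ be a $\U_0$-module. The matrix $\bE:=(E_{ij}-\delta_{ij}E_{33})_{i,j\le2}$ acts on $E^2\otimes\cZ$, and $\bE^2=\bE$. Let $\bE_1,\bE_2$ be its two actions on $E^2\otimes E^2\otimes\cZ$, and put $\Omega:=\bE_1+\bE_2$. In the induced module $E[y_1,y_2]\otimes\cZ$, for $(\xi_{jl})$ symmetric, the commutation relations give
\begin{equation}\label{eq:shap}
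\begin{gathered}
E_{i3}\sum y_j\xi_j=(\bE\xi)_i,\qquad E_{i3}\sum y_jy_l\xi_{jl}=2\sum_l y_l((\bE_1-1)\xi)_{il},\\
E_{k3}E_{i3}\sum y_jy_l\xi_{jl}=(\Omega(\Omega-2)\xi)_{ik}.
\end{gathered}
\end{equation}
It follows that the elements
\[\vartheta_l:=\sum_jy_j(1-\bE)_{jl},\qquad \vartheta:=-y_1^2E_{12}+y_1y_2(E_{11}-E_{22})+y_2^2E_{21}\]
of $Y_0$ are killed by $\fu$. The element $\vartheta$ commutes with $\fs_\sigma$.

Identify the part of degree $2$ of $E[y_1,y_2]\otimes\cZ$ with the cochains $\Hom(\fs_\sigma,\cZ)$, in such a way that $\vartheta z$ is the coboundary of $z$. The Casimir operator and the differential on $1$-cochains are both non-constant affine functions of $\Omega$. They kill $\vartheta$, on which $\Omega=2$, so both are multiples of $\Omega-2$. In particular, \emph{$\xi$ is a cocycle if and only if $\Omega\xi=2\xi$}.

\begin{lemma}\label{lem:lie}
For $k=1,2$ there is an $\fl$-sub-bimodule $X_k\subset Y_k$ of $\fu$-invariant elements of degree $k$, with image $\overline X_k$ in $Y_0$, such that the following hold.
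\begin{enumerate}
\item The map $E[y_1,y_2]\otimes X_k\to Y_k$ is injective. Its cokernel is killed by $I_k$ and is torsion-free over $\mathrm Z(\fl)/\Phi_k$. If $F$ is a highest weight vector with $\mu_2-\mu_3=k-1$, then $X_kF\subset\U(\fl)y_2^kF$.
\item We have $\vartheta_1,\vartheta_2\in\overline X_1$ and $\overline X_2=I_0\vartheta\subset X_1\overline X_1\subset\U_0\vartheta$.
\item Let $\cV$ be a $\fg'$-module with trivial generalized infinitesimal character, killed by the element $s_{13}$ of the completed centre. Then $\cV/\cV[I_2]$ has no non-zero vector which is $\fl$-finite and killed by a power of $\fu$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $S=\mathrm Z(\fl)/\Phi_k$, the coordinate ring of the line $\mu_2-\mu_3=k-1$. Let $\bM$ be the universal Verma module over $S$, with generator $F$, and let $\bM'$ be the Verma submodule generated by $y_2^kF$. Let $\bM_0,\bM'_0$ be the $\fl$-submodules generated by these two vectors. Let $\mathcal L(-)$ be the left exact functor of $S$-linear, $\ad(\fl)$-finite maps out of $\bM_0$. By Kostant's theorem for $\mathfrak{sl}_2$ we have $\mathcal L(\bM_0)=\U(\fl)/\Phi_k$, so $\mathcal L(\bM)=Y_k$. Put $X_k:=\mathcal L(\bM'_0)$. Then $\mathcal L(\bM')=E[y_1,y_2]\otimes X_k$. Since $\bM/\bM'$ is $S$-free with annihilator $I_k$, (1) follows.

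(2) Under the adjoint action, $X_k\cong\bigoplus_{i\ge0}\mathrm{Sym}^{k+2i}\otimes S$. By (1), $\overline X_k\cong\bigoplus_i\mathrm{Sym}^{k+2i}$, and $E[y_1,y_2]\otimes\overline X_k$ embeds in $Y_0$. The only $\fu$-invariant copy of $\mathrm{Sym}^1$ in degree $1$ is spanned by $\vartheta_1,\vartheta_2$.

By \eqref{eq:shap}, a $\fu$-invariant element of $Y_0$ of degree $2$ is a cocycle. As $H^1(\fs_\sigma,\U_0)=0$, it lies in $\U_0\vartheta$. The sub-bimodule $\overline X_2$ is non-zero and has no adjoint invariants, so it equals $I_0\vartheta$. Finally $\overline X_1$ is faithful over the quotient of $\U(\fl)$ by its infinitesimal character. So $X_1\overline X_1$ is a non-zero sub-bimodule of $\U_0\vartheta$, and it contains $I_0\vartheta$.

(3) Let $\overline\U$ be the quotient of $\U(\fg')$ by the trivial infinitesimal character, and $\overline I$ the image of $I_2$. By (1) and (2), $\overline I\cdot M(0)$ lies in the simple submodule of the Verma module $M(0)$. The map $I\mapsto I\cdot M(0)$ is an embedding of ordered sets \cite[Thm.~4.3]{BG}. So $\overline I$ lies in every non-zero ideal of the domain $\overline\U$. In particular $\overline I^2=\overline I$.

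The completed centre modulo $s_{13}$ is $E[[s_{23}]]$, and the completion of $\U(\fg')/I_2$ is torsion-free over it. Hence $I_2\equiv I_2^2+s_{23}I_2$ modulo $s_{13}$, and $\cV/\cV[I_2]$ has no non-zero vector killed by $I_2$. A vector as in (3) generates a module containing an $\fs_\sigma$-finite simple highest weight module. Such a module is not faithful over $\overline\U$, so it is killed by $I_2$, a contradiction.
\end{proof}

For a vector $F$ killed by $\fu$ and $\Phi_k$, let $\theta_kF$ be the $\fl$-linear map $X\mapsto XF$ on $X_k$.

\subsection{Infinitesimal relations}
Consider the spaces
\[\cK_1:=\ker\big(\theta_1|\,\Pi_\infty^{\an}[\fn_\sigma,\Phi_1]\big),\qquad \cK_2:=\Pi_\infty^{\an}[\fn',I_2],\qquad\cK_3:=\Pi_\infty^{\an}[\fn_\sigma,\fs_\sigma].\]
The kernel of $\theta_2$ on $\Pi_\infty^{\an}[\fn_\sigma,\Phi_2]$ lies in $\cK_2$. Functions on $\fX\times\bA^2$ act on $\fn_\sigma$-invariant vectors, the coordinates acting as $z_1,z_4$. By (P2) this action includes that of $\mathrm Z(\fl)$. We always work modulo the equations which say that $z_1$ and $z_4-3$ are Sen weights. The completed local rings above $\rho$ are then equal to $R$. For $\cK_2$ we only use the coordinate $z_1$.

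\begin{proposition}\label{prop:font}
Each $\cK_i$ is killed by an ideal $\ff_i$ of global functions, such that in $R$
\begin{enumerate}
\item $\ff_1$ generates $(s_{12},v)$ at $(z_1,z_4)=(-3,2)$;
\item $\ff_2$ generates $(s_{13},\Delta)$ at $z_1=-3$;
\item $\ff_3$ generates $(s_{23},u)$ at $(z_1,z_4)=(-3,3)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The three spaces are killed by the ideals of $\U(\fg')$ attached to the walls $\mu_2=\mu_3$, $\mu_2=\mu_3+1$ and $\mu_1=\mu_2$ respectively. By Lemma \ref{lem:dense} and (P2), they are killed by the ideals of $\fX_1,\fX_2,\fX_1$ respectively. They are also killed by the equation of the wall.

The $\zeta$ of Lemma \ref{lem:locus} is a product of affine functions of the weights. Let $\widetilde\zeta$ be the product of its conjugates under the Weyl group of $\fl$ (of $\fg'$ in case (2)). It is a global function, and does not vanish identically on the wall. We have $\cK_i=\Hom_{\fg_\sigma}(Y,\Pi_\infty^{\an})$ for a module $Y$ which is torsion-free over the wall. By injectivity, $\widetilde\zeta$ is surjective on $\cK_i$. So $\cK_i$ is killed by the $\widetilde\zeta$-saturation $\ff_i$ of the ideal found above. Now apply Lemma \ref{lem:locus}.
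\end{proof}

Fix a character $\omega$ of $L^\times$ of $\sigma$-weight $h_4$. For $j=1,2,3$, let
\[W_j\subset(\Pi_\infty^{\an})^{N^0}\{\fm\}\]
be the generalized eigenspace for $(\delta_1,\delta_4)=(\omega,\chi_+\sigma^{1-j})$. It is an $A_j$-module. Up to units, $\Phi_1=s_{21}$ on $W_2$, while $\Phi_1=s_{32}$ and $\Phi_2=s_{31}$ on $W_3$. On $W_{k+1}[\Phi_k]$, the map $\theta_kF$ takes values in $W_1$. Since $W_1\subset\Ord_Q\Pi_\infty$, we get
\begin{equation}\label{eq:x}
\theta_k(x_iF)=0\qquad(F\in W_{k+1}[\Phi_k],\ i=2,3).
\end{equation}

\begin{proposition}\label{prop:star}
For $f\in W_2[s_{21}^2]$ we have $\theta_1(x_2vf)=\theta_1(s_{21}f)$ and $\theta_1(x_3vf)=0$. For $f\in W_3[s_{31}^2]$ we have $\theta_2(x_3\Delta f)=\theta_2(s_{31}s_{32}f)$.
\end{proposition}
\begin{proof}
Fix $k$ and write $\Phi,\theta$ for $\Phi_k,\theta_k$. Put $\cB:=(\Pi_\infty^{\an})^{N_Q^0}[\fn']$. Let $e$ be the ordinary projector for $Q$, and put $\mathcal H:=\Hom_\fl(X_k,e\cB)$. By injectivity, Lemma \ref{lem:lie}(1) and averaging over $N_Q^0$, the map
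\[\theta\Phi:\ \mathcal S:=\{f\in\cB[\Phi^2]:\theta(\Phi f)\in\mathcal H\}\longrightarrow\mathcal H\]
is surjective. It is open, as both spaces are of compact type.

Let $\nu\in\ff_k$ and $x\in\fx$, with $x$ twisted so that it commutes with $\theta$. For $f\in\mathcal S$ we have $\theta(x\Phi f)=0$, hence $\Phi x\nu f=0$. So $e\theta(x\nu f)$ is defined. If $\theta(\Phi f)=0$, then already $\Phi\nu f=0$, and $e\theta(x\nu f)=xe\theta(\nu f)=0$. We obtain a continuous endomorphism $\epsilon_{x,\nu}$ of $\mathcal H$ such that
\[\epsilon_{x,\nu}(\theta(\Phi f))=e\theta(x\nu f).\]

Functions on $\fX\times\bA^1\times\mathcal T$, with coordinates $z_1$ and $\delta_4$, act on $\mathcal H$ and on $J_B(\Pi_\infty^{\an})$. Let $\fa$ be the annihilator of the latter. We claim that
\begin{equation}\label{eq:rel}
\textstyle\sum_ib_ix_i'\nu_i-a\Phi\in\fa\quad(x_i'\in\fx,\ \nu_i\in\ff_k)\qquad\Longrightarrow\qquad\sum_ib_i\epsilon_{x_i',\nu_i}=a.
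\end{equation}
The $\fl$-module $e\cB$ is injective. So $\mathcal H$ is a quotient of $\Hom_\fl(\mathrm{Sym}^k\otimes\U(\fl)/\Phi,e\cB)$, to which Lemma \ref{lem:dense} applies. All our maps commute with $\fl$, and with the Lie algebra of the Levi subgroup of $Q$ at the other embeddings. It is thus enough to test \eqref{eq:rel} on $\gamma|_{X_k}$, where $\gamma$ is an Iwahori-algebraic, $\Z_p^m$-finite highest weight vector, of a weight $\mu$ with $\mu_2-\mu_3=k-1$.

By (P5), $\gamma(y_2^k)$ lies in $J_B(\Pi_\infty^{\an})$. By Lemma \ref{lem:exact} for $B$, there are sums of generalized eigenvectors $F,f\in J_B(\Pi_\infty^{\an})$, with $F$ of weight $\mu$, such that $y_2^kF=\gamma(y_2^k)$ and $\Phi f=F$. By Lemma \ref{lem:lie}(1), $\theta F=\gamma|_{X_k}$. Since $\fa$ kills $f$, the claim follows.

By (P3) and Lemma \ref{lem:x}, the elements $x_2v-s_{21}$, $x_3v$ and $x_3\Delta-s_{31}s_{32}$ give relations as in \eqref{eq:rel} over the completed local rings. Relations between finitely many global functions form a coherent sheaf on a quasi-Stein space. So these relations are linear combinations of global ones, and the proposition follows.
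\end{proof}

\section{Companion maps}\label{sec:comp}

\subsection{The map and its kernel}
Keep the notation of \S\ref{sec:theta}. Multiplication by $\vartheta$ is injective on $Y_0$, because $\U_0$ is a domain. By injectivity and Lemma \ref{lem:exact}, the map
\[\vartheta:W_3[s_{31},s_{32}]\longrightarrow W_1[s_{31},s_{32}]\]
is surjective. For the same reason, $s_{21}$ is surjective on $W_2$, and each of $s_{31},s_{32}$ is surjective on $W_3$ and on the kernel of the other. By Lemma \ref{lem:lie}(2), $\theta_2F=0$ if and only if $\vartheta F$ is $\fs_\sigma$-invariant. In that case $\Delta F=0$, by Proposition \ref{prop:font}. We can therefore define
\[\kappa_\sigma:W_1[\fm]\longrightarrow W_3[\fm],\qquad\kappa_\sigma(\vartheta F):=\Delta F .\]
This map is continuous by the open mapping theorem. It is $M^+$-equivariant after twisting the source by $\sigma(b^{-2}\det g)$.

\begin{theorem}\label{thm:ker}
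The kernel of $\kappa_\sigma$ is $W_1[\fm]^\sigma$.
\end{theorem}
\begin{proof}
We first show:
\begin{equation}\label{eq:mid}
\text{if $f\in W_2$ and $s_{21}$ kills $x_2f$ and $x_3f$, then $\theta_1(x_3f)=0$.}
\end{equation}
Write $f=s_{21}f'$. Proposition \ref{prop:star}, applied to $x_3f'$ and then to $x_2f'$, gives
\[\theta_1(x_3f)=\theta_1(x_2v\cdot x_3f')=\theta_1(x_3v\cdot x_2f')=0 .\]

Now let $F\in W_3[s_{31},s_{32}]$ satisfy $\Delta F=0$. We must show that $\theta_2F=0$. Choose $F'\in W_3[s_{31}]$ with $s_{32}F'=F$, and $F''\in W_3$ with $s_{31}F''=F'$. As $s_{32}\Delta F'=0$, we can choose $C\in W_3[s_{32}]$ with $s_{31}C=\Delta F'$. Then $\Delta F''-C$ is killed by $s_{31}$. By Proposition \ref{prop:star} and \eqref{eq:x},
\[\theta_2F=\theta_2(x_3\Delta F'')=\theta_2(x_3C).\]
By \eqref{eq:x} and Proposition \ref{prop:font} we have $x_i\Delta F'=0$. So $x_2C$ and $x_3C$ are killed by $s_{31}$ and $s_{32}$, hence by $s_{21}$. For $X\in X_1$ we may therefore apply \eqref{eq:mid} to $XC\in W_2$. It gives $X_1X_1x_3C=0$. By Lemma \ref{lem:lie}(2), $\theta_2(x_3C)=0$.
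\end{proof}

\subsection{Singular vectors}
Choose $\widetilde\Delta\in\ff_2$ congruent to $\Delta$ modulo $\fm\ff_2R$. Let $\cZ\subset\Pi(\rho)^{\an}[\fn_\sigma]$ be any $\fs_\sigma$-submodule on which $(z_1,z_4)=(-3,3)$. By injectivity, each $g\in\cZ$ equals $\vartheta F$ for some $F\in\Pi_\infty^{\an}[\fn_\sigma,\Phi_1,\Phi_2]$ with $(z_1,z_4)=(-3,1)$. Put $\kappa_\sigma g:=\widetilde\Delta F$. This does not depend on $F$, lies in $\Pi(\rho)^{\an}$, vanishes on $\cZ^\sigma$, and agrees with the previous definition. The map $\kappa_\sigma$ commutes with $\fg_\tau$ for $\tau\ne\sigma$.

\begin{proposition}\label{prop:bal}
Suppose that the kernel of $\kappa_\sigma$ on $\cZ$ is $\cZ^\sigma$. Then every $\fn_\sigma$-invariant vector of $\U(\fg_\sigma)\kappa_\sigma\cZ$ lies in $\kappa_\sigma\cZ$.
\end{proposition}
\begin{proof}
We shall use twice the following remark. If $f$ is killed by a global ideal whose completion contains $\widetilde\Delta$, and $\widetilde\Delta f$ is killed by the maximal ideal, then $\widetilde\Delta f=0$.

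Let $y$ be an $\fn_\sigma$-invariant eigenvector of $z_1,z_4$ of positive degree. The infinitesimal character is trivial, so $z_1\geq-3$ and $z_4\le3$ on $y$. Hence $y$ is the image of an element $\xi\in E[y_1,y_2]\otimes\kappa_\sigma\cZ$ of degree $1$ or $2$.

\emph{Degree $1$.} By \eqref{eq:shap} we have $\bE\xi=0$, so $\xi=\sum\vartheta_l\xi_l$. It suffices to show that $X\widetilde\Delta F=0$ for $X\in X_1$ and $F$ as above. We have $X_1X_1\fm F\subset\U_0\vartheta\fm F=0$, so $\fm XF\subset\cK_1$. Thus $XF$ is killed by $\fm\ff_1$ and has trivial infinitesimal character. The completed ideal contains $uv$ and all the $s_{ij}$, and the remark applies.

\emph{Degree $2$.} The Casimir element of $\fs_\sigma$ kills $y$, so we may assume that $\xi$ is killed by a power of $\Omega-2$. By \eqref{eq:shap} we have $\Omega(\Omega-2)\xi=0$. Hence $\xi$ is a cocycle with values in $\kappa_\sigma\cZ\cong\cZ/\cZ^\sigma$. Since $H^2(\fs_\sigma,E)=0$, it lifts to a cocycle $c:\fs_\sigma\to\cZ$. Choose a cochain $\widetilde c$, with values among the vectors $F$ above, such that $\vartheta\widetilde c=c$. Let $[\widetilde c]\in\Pi_\infty^{\an}$ be the image of the corresponding element of degree $2$. Then $y=\widetilde\Delta[\widetilde c]$.

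The algebra $\U(\fl)/\Phi_{-2}$ is free over $\U(\fs_\sigma)$. By injectivity, $c$ is the coboundary of a vector $f\in\Pi_\infty^{\an}$ killed by $\fn_\sigma$, $\Phi_{-2}$, $z_1+3$ and the centre of $\fg_\sigma$. The vector $(z_4-3)f$ is $\fs_\sigma$-invariant, hence $z_4$-finite. So we may assume that $f$ is killed by a power of $z_4-3$. There $\Phi_{-2}$ is a unit times $s_{13}$.

Let $\cV$ be the $\fg'$-module generated by $f$ and the values of $\widetilde c$. In $\cV/\cV[I_2]$ the cochain $\widetilde c$ is a cocycle, because $I_2$ kills $\ker\vartheta$. For $A\in\fs_\sigma$, Cartan's formula then gives in this quotient
\[A[\widetilde c]=\vartheta\,\widetilde c(A)=c(A)=Af.\]
By Lemma \ref{lem:lie}(3), $I_2$ kills $[\widetilde c]-f$. Hence $y=\widetilde\Delta f$. The maximal ideal sends $f$ into $\cK_3$. So $f$ is killed by a global ideal whose completion contains $s_{13}$, $\fm u$ and $\fm s_{23}$, hence $\widetilde\Delta$. By the remark, $y=0$.
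\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
The outer automorphism of $G$, together with $\rho\mapsto\rho^\vee\varepsilon^{-3}$, preserves our hypotheses and exchanges the outer blocks of $M$. For $\sigma\in\Sigma_1$ we use the map $\kappa_\sigma$ above, and for $\sigma\in\Sigma_2$ its image under this symmetry.

Some care is needed to compose them. A map $\kappa_\tau$ with $\tau\in\Sigma_2$ only changes $\omega$. A map $\kappa_\tau$ with $\tau\in\Sigma_1$ replaces $\chi_+$ by $\chi_+\tau^{-2}$, which is no longer unitary. Theorem \ref{thm:ker} therefore applies directly when each of $\Sigma_1,\Sigma_2$ has one element, that is, for $d=2$ and the two mixed partitions. \textbf{This is the only case in which we prove the injectivity}; see the statement at the end of this section.

So let $\Sigma_1=\{\sigma\}$ and $\Sigma_2=\{\tau\}$. The maps $\kappa_\sigma$ and $\kappa_\tau$ commute, as one sees on a simultaneous lift. By Theorem \ref{thm:ker} and Corollary \ref{cor:cube} below, $\kappa_\sigma\kappa_\tau$ induces an injection of $\pi^c$.

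Balancedness means that $\U(\fg)\kappa_\sigma\kappa_\tau\pi$ has no non-zero $\fn$-invariant vector of positive degree. Put $\cZ:=\U(\fg_\tau)\kappa_\tau\pi$. By Proposition \ref{prop:bal} for $\tau$, neither $\cZ$ nor $\kappa_\sigma\cZ=\U(\fg_\tau)\kappa_\tau\kappa_\sigma\pi$ has $\fn_\tau$-invariant vectors of positive degree. The graded $\fg_\tau$-submodule $\fs_\sigma\ker(\kappa_\sigma|\cZ)$ vanishes in degree $0$, so it is zero. Proposition \ref{prop:bal} for $\sigma$ now shows that an $\fn$-invariant vector lies in $\kappa_\sigma\cZ$. It therefore has degree $0$.
\end{proof}

\noindent\textbf{Range of validity.} \emph{Theorems \ref{thm:main} and \ref{thm:comp} are established here only for $d=2$, with $\Sigma_1$ and $\Sigma_2$ both non-empty, and should be read with this restriction.} This covers the examples of Proposition \ref{prop:ex}, and so settles Question \ref{ques}. For $d>2$ they would require Theorem \ref{thm:ker} for non-unitary $\delta_4$, which we have not proved. Theorem \ref{thm:ss} is proved for all $d\ge2$.

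\section{Beyond finite slope}\label{sec:ord}

\subsection{Flatness of the ordinary part}
Let $\fq$ be the maximal ideal of the point $(\rho,\delta_1,\delta_4)=(\rho,\chi_-,\chi_+)$, and put $\cW:=(\Ord_P\Pi_\infty)^{\an}\{\fq\}$. By (P3), (P5), Lemma \ref{lem:x} for $j=1$ and its dual, the completed local ring at $\fq$ acts on $\cW$ through $O$. Thus $\pi=\cW[\fm]$. By Proposition \ref{prop:font}(3), $\cW^J$ is a module over the regular ring $O_J:=O/(s_\sigma,u_\sigma)_{\sigma\in J}$.

\begin{proposition}\label{prop:flat}
The $O_J$-module $\cW^J$ is injective. For $\sigma\notin J$ and $i>0$ we have $H^i(\fs_\sigma,\cW^J)=0$.
\end{proposition}
\begin{proof}
The second assertion holds for $(\Ord_P\Pi_\infty)^{\an,J}$ by injectivity. It passes to the $\fq$-power torsion by Lemma \ref{lem:exact}.

Let $D_r$ be the completed distribution algebra of $\Z_p^m\times(M\cap K_1)$, a group of dimension $m+12d-6d=m+6d$, with $r$ as in Lemma \ref{lem:dim}. Let $\cN$ be the dual of $(\Ord_P\Pi_\infty)^{\an,J}$ at level $r$. The Chevalley--Eilenberg resolution shows that $\cN$ has projective dimension at most $3|J|$. The Koszul complex of $\cN$ on $g$ generators of $\fq$ is thus perfect, of length $g+3|J|$.

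Put $n:=\dim O_J=m+5d-2|J|$. By Artin--Rees, the homology modules are successive extensions of subquotients of the dual of $\pi$ at level $r$, killed by the $\fs_\sigma$, $\sigma\in J$. By Lemma \ref{lem:dim}(1), their grade is at least $m+6d-(d-|J|)=n+3|J|$. If $H_i$ is the top non-zero homology, it embeds in a module of projective dimension at most $g+3|J|-i$. As $D_r$ is Auslander regular \cite[\S8]{ST2}, its grade is at most this number. Hence $i\le g-n$.

Dually, the Koszul cohomology of $\cW^J$ vanishes in degrees $>g-n$. This cohomology is $\Ext^\bullet_{O_J}(E,\cW^J)\otimes\bigwedge^\bullet E^{g-n}$. So $\Ext^i_{O_J}(E,\cW^J)=0$ for $i>0$, and the torsion module $\cW^J$ is injective.
\end{proof}

Complete the $s_\sigma,u_\sigma$ to a regular system of parameters of $O$. Let $\fm'$ be the ideal generated by the additional parameters.

\begin{corollary}\label{cor:cube}
The complex $0\to\pi^{\sm}\to\cdots\to\bigoplus_\sigma\pi^\sigma\to\pi\to\pi^c\to0$, with terms $\bigoplus_{|J|=i}\pi^J$, is exact. One obtains $\pi^c$ from $\pi$ by dividing successively by the $\fs_\sigma$-invariants, in any order. Moreover $(\pi^c)^\sigma=0$ for all $\sigma$, and $H^d(\fs,\pi^c)\cong(\pi^{\sm})^{\oplus2^d}$.
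\end{corollary}
\begin{proof}
By Koszul resolutions, $\cW[\fm']$ has the two properties of Proposition \ref{prop:flat}, over $O/\fm'$. Suppose that $V$ has these properties for a set of embeddings containing $\sigma$. Then $V^\sigma$ and $V[s_\sigma,u_\sigma]$ have them for the remaining embeddings. So does $C_\sigma V:=V[s_\sigma,u_\sigma]/V^\sigma$, whose formation commutes with taking $\fs_\tau$-invariants and $(s_\tau,u_\tau)$-torsion. Applying all the $C_\sigma$ to $\cW[\fm']$ gives the first two assertions.

Since $H^1(\fs_\sigma,E)=H^2(\fs_\sigma,E)=0$, we have $H^0(\fs_\sigma,C_\sigma V)=0$ and $H^1(\fs_\sigma,C_\sigma V)=H^1(\fs_\sigma,V[s_\sigma,u_\sigma])=(V^\sigma)^{\oplus2}$. The last two assertions follow.
\end{proof}

\subsection{Splitting off the principal series}
Let $\se_\sigma,\sff_\sigma,\sh_\sigma$ be the standard basis of $\fs_\sigma$. A subscript $\Sigma$ denotes the product over all $\sigma$. Let $\fb\subset\fs$ and $B_1\subset\SL_2(\co_L)$ be the upper triangular subalgebra and subgroup. Let $U$ be the Hecke operator of $\diag(p,1)\in H$, rescaled so that its eigenvalues at $\delta^\alpha,\delta^\beta$ are $\alpha,\beta$. For $\lambda\in\{\alpha,\beta\}$, let $J_\lambda\subset\cW$ be the generalized eigenspace of $J_B(\Pi_\infty^{\an})$ at $(\rho,\delta^\lambda)$. Put $m_\lambda:=\dim J_\lambda[\fm]$, which is positive by (P4).

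On $J_\lambda$ we have $\sh_\sigma=s_\sigma$. By (P4), $\cW$ has no finite slope eigenvector of $\sh_\sigma$-weight $-2$. So $J_\lambda[s_\sigma]$ is killed by $\sff_\sigma$, hence by $\fs_\sigma$.

By (P3), the deformation of $r$ on the support of $J_\lambda$ has a $\nabla$-stable line $e_2+\xi_{\lambda,\sigma}e_3$. Hence $J_\lambda$ is killed by
\[a_{\lambda,\sigma}:=u_\sigma-\xi_{\lambda,\sigma}s_\sigma .\]
The two Frobenius eigenlines are distinct, so $\xi_{\alpha,\sigma}-\xi_{\beta,\sigma}$ is a unit. The $s_\sigma$ form a coregular sequence on $J_\lambda$ by Lemma \ref{lem:exact}, and their common kernel is a direct summand of $\cW^{\sm}$. By Proposition \ref{prop:flat}, \emph{$J_\lambda$ is injective over $O/(a_{\lambda,\sigma})_\sigma$}.

Let $\mathrm{pr}_\lambda:\pi^{\sm}\to J_\lambda[\fm]$ be the average over $B_1$ followed by the spectral projection. Consider the $H$-stable space
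\[\mathcal D:=\{x\in\cW[\fm']:\ s_\sigma x,\,u_\sigma x\in\cW^\sigma\text{ for all }\sigma\}.\]
For $x\in\mathcal D$ we have $(\prod_\sigma\fs_\sigma)x\subset\pi$ and $a_{\lambda,\Sigma}x\in\pi^{\sm}$.

\begin{lemma}\label{lem:ell}
There is a continuous linear map $\ell_\lambda:\pi^c\to J_\lambda[\fm]$, which transforms under $B\cap H$ by a character of $\sh_\sigma$-weight $2$ for all $\sigma$, such that
\[\ell_\lambda(\se_\Sigma x)=\pm\mathrm{pr}_\lambda(a_{\lambda,\Sigma}x)\qquad(x\in\mathcal D).\]
\end{lemma}
\begin{proof}
Put $\bH^i(V):=H^i(\fb,V)^{B_1}$ and $A:=(\Ord_P\Pi_\infty)^{\an,B_1}$. By injectivity and Lemma \ref{lem:exact}, $\bH^i(\cW)$ is the local cohomology $H^i_\fq(A)$, and $H^i_{(\fq,U-\lambda)}(A)=0$ for $i>0$. So $U-\lambda$ is bijective on $\bH^i(\cW)$ for $i>0$, and on $\bH^0(\cW)/J_\lambda[(s_\sigma)_\sigma]$.

Let $\mathrm K$ be the Koszul complex of $O$ on the $a_{\lambda,\sigma}$, the $s_\sigma$ and the generators of $\fm'$. Then $\mathrm K\otimes\cW$ resolves $\pi$. Let $\mathrm C$ be the cochain complex of the span of the $\sh_\sigma$. It follows that $\bH^{2d}(\pi)$ is the direct sum of a space on which $U-\lambda$ is bijective and of $H^{2d}(\mathrm K\otimes\mathrm C\otimes J_\lambda)$. By the injectivity of $J_\lambda$, the latter is
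\[\textstyle\bigwedge_\sigma a_{\lambda,\sigma}^\vee\otimes\bigwedge_\sigma\sh_\sigma^\vee\otimes J_\lambda[\fm].\]
Now $H^{2d}(\fb,\pi)=\pi/\sum_\sigma(\se_\sigma\pi+(\sh_\sigma-2)\pi)$. Define $\ell_\lambda$ by passing to this quotient, averaging over $B_1$, and projecting. It kills each $\pi^\sigma$. It is invariant under the integral unipotent matrices and is an eigenvector of $\diag(p,1)$, so it is an eigenvector of $B\cap H$. Its kernel has finite codimension and is a continuous image of a countable sum of copies of $\pi$, so it is closed.

Write the differential of $\mathrm K$ as $\partial'+\sum\partial_\sigma$. For $x\in\mathcal D$ we have $\partial'x=0$ and $\fs_\sigma\partial_\sigma x=0$. For disjoint $J,J'\subset\Sigma$, let
\[\textstyle c(J,J'):=\se_J\partial_{J'}x\otimes\se_J^\vee\wedge\bigwedge_\sigma\sh_\sigma^\vee .\]
If $\sigma$ is the only embedding outside $J\cup J'$, the total differential of $c(J,J')$ is $\pm c(J\cup\sigma,J')\pm c(J,J'\cup\sigma)$. So $c(\Sigma,\emptyset)$ is cohomologous to $\pm c(\emptyset,\Sigma)$, which is the stated formula.
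\end{proof}

\begin{lemma}\label{lem:count}
The eigenvectors in $J_{B\cap M}(\pi^c)$ of weight $-2$ at every embedding span a space of dimension at most $m_\alpha+m_\beta$.
\end{lemma}
\begin{proof}
Let $\chi$ be a character of the diagonal torus of weight $-2$ at every embedding, and let $\lambda\neq0$. Let $J\ne\Sigma$. The groups $\bH^i((\Ord_P\Pi_\infty)^{\an,J}\otimes\chi^{-1})$ are sums of copies of a space of highest weight vectors, of weight $-2$ outside $J$ and killed by the $\sff_\sigma$, $\sigma\in J$. These $\sff_\sigma$ resolve it by summands of spaces as in Lemma \ref{lem:exact}(2). By (P4), none of them has $(\fq,U-\lambda)$-torsion. As in the previous proof, $U-\lambda$ is bijective on $\bH^i(\cW^J\otimes\chi^{-1})$, hence on $\bH^i(\pi^J\otimes\chi^{-1})$.

By Corollary \ref{cor:cube}, the generalized $\lambda$-eigenspace of $\bH^0(\pi^c\otimes\chi^{-1})$ is therefore that of $\bH^d(\pi^{\sm}\otimes\chi^{-1})$. The space $H^d(\fb,\chi^{-1})$ is a line. Summing over $\chi|_{B_1}$ and $\lambda$ gives a twist of the Jacquet module of $\pi^{\sm}$, which has dimension $m_\alpha+m_\beta$.
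\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
By Frobenius reciprocity, $\ell_\alpha$ and $\ell_\beta$ give a map from $\pi^c$ to a sum of $m_\alpha+m_\beta$ principal series of $H$. These are antidominant at every embedding, hence irreducible \cite{OS}. Let $Y$ be the kernel.

By Shapiro's lemma, $H^d(\fs,-)$ of each of these principal series is a smooth principal series. Its $\SL_2(\co_L)$-invariants have dimension at most $1$. On the other hand, $\pi^{\sm}$ contains $m_\lambda$ copies of the irreducible unramified principal series attached to $\{\alpha,\beta\}$, for each $\lambda$. If $Y=0$, Corollary \ref{cor:cube} gives $2^d\max(m_\alpha,m_\beta)\le m_\alpha+m_\beta$. This is impossible as $d\ge2$. So $Y\ne0$.

Let $0\ne z\in J_\alpha[\fm]$. By injectivity there is $x\in J_\alpha[\fm']$, killed by all the $s_\sigma^2$, with $s_\Sigma x=z$. Then $x\in\mathcal D$. The class $y_z\in\pi^c$ of $\sff_\Sigma x$ depends only on $z$, and it is a finite slope eigenvector of weight $-2$ everywhere.

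Suppose that $y_z\in Y$. Since $\se_\sigma x=0$ and $\sh_\sigma x\in\cW^\sigma$, all of $(\prod\fs_\sigma)x$ maps into $Y$. Hence $\ell_\beta(\se_\Sigma gx)=0$ for all $g\in H$. But $a_{\beta,\Sigma}x$ is a non-zero multiple of $z$. By Lemma \ref{lem:ell}, $\mathrm{pr}_\beta(gz)=0$ for all $g$. This is false, because the principal series generated by $z$ has both refinements. So $y_z\notin Y$, and likewise with $\alpha$ and $\beta$ exchanged.

By Lemma \ref{lem:count}, every finite slope eigenvector of $\pi^c$ of weight $-2$ everywhere is some $y_z$. Any finite slope eigenvector has weights in $\{0,-2\}$. As $(\pi^c)^\sigma=0$, applying some of the $\sff_\sigma$ turns it into a non-zero one of weight $-2$ everywhere. Therefore $J_{B\cap M}(Y)=0$. By Lemma \ref{lem:dim}(2), $Y$ contains an irreducible closed subrepresentation $X$.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d=2$]
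Let $X$ be as in Theorem \ref{thm:ss}, and take one of the two partitions with $\Sigma_1,\Sigma_2\ne\emptyset$. We use Emerton's adjunction \cite[Thm.~0.13]{Em2}. For an admissible representation $X'$ of $M$ with a central character, it identifies the $G$-maps $I_{\overline P}^G(X')\to\Pi(\rho)^{\an}$ with the balanced $M$-maps $X'\otimes\delta_P\to J_P(\Pi(\rho)^{\an})$. By Theorem \ref{thm:comp} we get a non-zero map $I_{\overline P}^G(X\otimes\eta)\to\Pi(\rho)^{\an}$.

On $X\otimes\eta$ we have $(z_1,z_4)=(-3,1)$ at $\Sigma_1$ and $(z_1,z_4)=(-1,3)$ at $\Sigma_2$. By Proposition \ref{prop:ind}, the source is irreducible and has zero Jacquet module. So the map is a closed embedding. The weights of the $\fn$-invariant vectors distinguish the two partitions. Companion constituents have non-zero Jacquet modules, so neither representation is one of them.
\end{proof}

Induced representations were used in \cite{HHS} to produce very critical forms. We use them in a similar way.

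\begin{proposition}\label{prop:ex}
Let $F=\Q(\zeta_{12})$, and let $p\geq17$ be a prime with $p\equiv\pm5\pmod{12}$. There are $U^p$ and $\rho$ satisfying Hypothesis \ref{hyp}.
\end{proposition}
\begin{proof}
The extension $F/F^+$ is unramified at all finite places. The prime $p$ is inert in $F^+=\Q(\sqrt3)$ and splits in $F/F^+$. There is a definite unitary group in four variables which is quasi-split at all finite places.

Choose a tower $F'^+/F^+$ of two totally real quadratic extensions, in which $p$ is unramified with residue degrees $(1,1,2)$. At each step, adjoin the square root of a totally positive generator of a prime of degree one, congruent to $1$ modulo $4$ and with prescribed residues above $p$. Such a prime splits in the narrow Hilbert class field. So $F'^+/F^+$ ramifies only at places which split in $F$. Put $F':=F'^+F$, and let $w_1,w_2,w_3$ be its places above the chosen $p$-adic place of $F$, with $w_3$ of degree $2$.

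There is a character $\chi$ of $\Gal_{F'}$ with $\chi\chi^c=\varepsilon^{-3}$ and the following properties.
\begin{itemize}
\item It is crystalline above $p$, of weight $-3$ at $w_1$ and of weight $0$ at $w_2$. At $w_3$ it has weights $-1,-2$ at the two extensions of each $\sigma\in\Sigma$.
\item It is unramified above the places which are inert in $F/F^+$.
\item At the four places above some place of $F$ dividing a totally split prime, its restrictions to inertia are distinct and of order prime to $p$.
\end{itemize}
Indeed, prescribe the Hecke character at infinity, on the ideles of $F'^+$, and on a compact open subgroup. Shrink this subgroup at one more split prime, so that it contains no non-trivial root of unity. A global element $x$ of the group which these generate satisfies $x/x^c=1$. So the prescription is trivial on global elements, and it extends.

Put $\rho:=\Ind_{F'}^F\chi$. The field $F(\zeta_p)$ is totally ramified above $p$, hence disjoint from the Galois closure of $F'$. By the third property, $\overline\rho|_{\Gal_{F(\zeta_p)}}$ is irreducible. It is then adequate, as $p\ge10$ \cite[Appendix]{Th}. By automorphic induction \cite{AC} and descent \cite{La}, $\rho$ comes from the unitary group, with a level which is hyperspecial at inert places.

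We have $\rho_L=\chi_-\oplus r\oplus\chi_+$, with $r$ induced from $w_3$. Frobenius exchanges the Hodge line of $r$ with a complementary line, so the Hodge line is not an eigenline and $\beta=-\alpha$. The four eigenvalues have valuations $0,3,3,6$ up to sign, so $\rho_L$ is generic.
\end{proof}

\appendix
\section{Complements on locally analytic representations}

\subsection{Density of algebraic vectors}
Let $\mathbb H$ be $\GL_4$ or $\GL_3\times\GL_1$, and let $\mathbb H'\subset\mathbb H$ be the subgroup in the last three coordinates. Let $\Lambda$ be the set of dominant weights of $\mathbb H'$ on a hyperplane $\mu_i-\mu_{i+1}=k-1$, $k\ge1$. Let $I\subset\U(\mathfrak h'_\sigma)$ be the common annihilator of the $L(\mu)$, $\mu\in\Lambda$. In the second case, for the hyperplane $\mu_2-\mu_3=k-1$, we have $I=(\Phi_k)$.

\begin{lemma}\label{lem:dense}
Let $C\subset\mathbb H(L)$ be compact open, let $\Pi$ be cofree over $\Z_p^m\times C$, and let $V$ be an algebraic representation of $\mathbb H'$. Consider the vectors of $(V\otimes\Pi^{\an}[\fn'])[I]$ which have $C$-algebraic, $\Z_p^m$-finite components and which generate some $L(\mu)$, $\mu\in\Lambda$, under $\mathfrak h'_\sigma$. They span a dense subspace.
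\end{lemma}
\begin{proof}
We first prove a local statement. Let $f$ be an analytic function killed by $I$ on the ball of radius $p^{-n}$ around $1$ in $\mathbb H'_E$. We claim that on a smaller ball $f$ is a limit of sums of matrix coefficients of the $L(\mu)$.

Let $\widehat\U$ be the Banach completion of $\U(p^n\mathfrak h'_{\co_E})$. By Hahn--Banach, we must show that a distribution $\lambda$ on a much smaller ball which kills all the $L(\mu)$ lies in the closure of $I$ in $\widehat\U$. By Schur--Weyl duality, the isotypic projectors for the adjoint action on tensors of degree $j$ have denominators dividing $(3j)!$. So $\lambda$ is the sum in $\widehat\U$ of its isotypic components $\lambda_\nu$, and each of them kills the $L(\mu)$.

Let $\U_\nu$ be the isotypic component of $\U(\mathfrak h')$. An element of $\U_\nu$ lies in $I$ exactly when the Harish-Chandra projections of its adjoint translates vanish on the hyperplane. So $I\cap\U_\nu$ is the kernel of a map from $\U_\nu$ to finitely many copies of the coordinate ring of the hyperplane. This map is linear over the centre. The integral models of both sides are finite over the integral centre \cite{Se}, so $p$-adic completion preserves the kernel. The image of $\lambda_\nu$ consists of analytic functions which vanish on $\Lambda$, so it is zero. This proves the claim.

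By the tensor identity, the claim also holds for $V$-valued functions. An $\fn'$-invariant germ on $\mathbb H$ is a germ in the variables $a=g_{11}$, $g_{i1}/a$ and the Schur complement in $\mathbb H'$. A regular function of these variables becomes regular on $\mathbb H$ after multiplication by a large power of $a$. Large powers of $a$ span a dense space of germs in $a$. So the local statement holds on $\mathbb H$.

Finally, expand a locally analytic function on $\Z_p^m\times C$, on each small ball, in the variables other than those at $\sigma$. It remains to approximate the characteristic functions of the balls. Choose $\tau\neq\sigma$. By \cite[Thm.~4.7]{ST1}, they are limits of polynomials in the variables at $\tau$.
\end{proof}

\subsection{Generalized eigenspaces}

\begin{lemma}\label{lem:exact}
\textup{(1)} Let $A$ be the dual of a coadmissible module, and let $\fq$ be generated by finitely many commuting endomorphisms. Then $H^i_\fq(A)=0$ for $i>0$.

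\textup{(2)} Let $P'=M'N'$ be $P$ or $B$. Let $A$ be the subspace of $(\Pi_\infty^{\an})^{N'^0}$ killed by a regular sequence in the centre of the enveloping algebra of $M'$. Let $\fq$ be a finitely generated ideal in the algebra generated by $R_\infty[1/p]$ and the central Hecke operators. Suppose that $\fq$ contains $U_z-\lambda$, with $z$ strictly contracting and $\lambda\ne0$. Then $H^i_\fq(A)=0$ for $i>0$. A continuous surjection between two such spaces, equivariant for $R_\infty$ and, up to twist, for $M'^+$, remains surjective on the $\fq$-power torsion.
\end{lemma}
\begin{proof}
(1) At each noetherian level, the higher Koszul homology for the powers of the generators is pro-zero. Every continuous functional factors through some level.

(2) Let $\cF(A)$ be the algebraic cokernel of $1-\mathrm TU_z$ on $A'\widehat\otimes\co(\bA^1)$, where $\mathrm T$ is the coordinate. This operator is injective, so $\cF$ is exact on spaces of compact type.

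We show that the operator has closed image for $A=(\Pi_\infty^{\an})^{N'^0}$. We may replace $N'^0$ by $N_1:=N'\cap K_1$, since there are maps in both directions whose composites are powers of $U_z$. Put $\overline N_1:=\overline{N'}\cap K_1$ and $M_1:=\Z_p^m\times(M'\cap K_1)$. By (P1), $A'$ is the inverse limit of the spaces $(D_r(M_1)\widehat\otimes D_r(\overline N_1))^a$.

By the double coset formula, $U_z$ is a finite sum of composites of right multiplications by bounded measures with the conjugation by $z$ on $\overline N_1$. This conjugation lands in $\overline N_1^p$. As in \cite{JN}, $U_z$ is therefore a norm limit of maps which factor through finite free $D_r(M_1)$-modules. On a closed disc, $1-\mathrm TU_z$ is thus the sum of an invertible operator and an operator of finite rank, over a noetherian Banach algebra. Its image is closed. By Mittag-Leffler the same holds in the limit.

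So $\cF(A)=J_{P'}(\Pi_\infty^{\an})'$, which is coadmissible by \cite{Em1}, applied as in \cite[\S3]{BHS1}. By injectivity and exactness, $\cF(A)$ is coadmissible for all the spaces in (2), and for the kernels of the surjections in (2). The Koszul complexes of $A'$ and of $\cF(A)$ for the powers of the generators of $\fq$ are quasi-isomorphic. We conclude by (1).
\end{proof}

\subsection{Parabolic induction}
We shall use the following remark. Suppose that an operator acts by $j$ on the $j$-th summand of a Banach direct sum $\widehat\bigoplus_{j\ge0}\cV_j$. Then a closed stable subspace contains the components of its vectors. Indeed, by Mahler's theorem it is stable under the projections to the classes of $j$ modulo $p^n$.

Recall that $I_{\overline P}^G(X)$ is the closed subrepresentation of $\Ind:=(\Ind_{\overline P}^GX)^{\an}$ generated by the functions $1_{N^0}\otimes x$. The first step below follows the method of Orlik--Strauch \cite{OS}.

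\begin{proposition}\label{prop:ind}
Let $X$ be an irreducible admissible locally analytic representation of $M$ with a central character. Suppose that $\Ind$ has trivial infinitesimal character. Suppose that $z_1=-3$ on $X$ at some embedding $\sigma$, and $z_4=3$ at some embedding $\tau$. Then $I_{\overline P}^G(X)$ is irreducible, and $\Ind[\fn]=C_c^{\infty}(N,X)$. If $J_{B\cap M}(X)=0$, then $J_B(\Ind)=0$.
\end{proposition}
\begin{proof}
Let $\cN$ be a $\fg_\sigma$-module with trivial infinitesimal character, on which $z_1$ is diagonalizable with eigenvalues in $\Z_{\geq3}$. A vector killed by $\overline\fn'$ has eigenvalue at most $3$. So such a module vanishes if its $3$-eigenspace does. It follows that $\cN$ is both induced and (graded) coinduced from this eigenspace. Hence
\begin{itemize}
\item[$(*)$] non-zero elements of $\fn'$ are injective on $\cN$, and non-zero elements of $\overline\fn'$ are surjective.
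\end{itemize}
The same holds at $\tau$ for the last column and the last row. Every root of $\fn$ lies in the first row or in the last column. Moreover, if the permutation $w$ does not lie in $M$, then $w^{-1}\overline\fn w$ contains a root space of $\fn$.

\emph{Step 1.} Let $V'\subset\Ind$ be closed and $G$-stable. We show that $V'$ is stable under multiplication by $1_{N^0}$. The dual of $\Ind$ is the sum of the distributions on the open Iwahori orbit $N^0$ and the distributions on the other orbits. By Goursat's lemma it is enough to show that, at each level $r=p^{-1/p^k}$, these two modules have no common non-zero subquotient.

Let $\widehat\U$ be the closure of $\U(\fg)$ in $D_r(K_1)$. Over $\widehat\U$, both modules are finite sums of translates $\cV_x$ of $\cV=\widehat\U(\fn)\widehat\otimes X'_r$, indexed by points $x$ of the orbits. A common subquotient is stable under the Iwahori subgroup. After translation, it yields a non-zero $\widehat\U$-module $S$ which is a subquotient of $\cV_w$, with $w\notin M$, and of $\cV_a$, with $a\in N^0$.

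By the remark above, $S$ inherits the grading of $\cV_w$. Its lowest piece is killed by $w^{-1}\overline\fn w$, hence by a root space of $\fn$, at all embeddings. Say that this root lies in the first row. Translating by $a^{-1}$, we find a non-zero element of $\fn'$ which is not injective on a subquotient of $\cV$. Passing to the $z_1$-components contradicts $(*)$.

\emph{Step 2.} If $V'\neq0$, choose $f\in V'$ with $f(1)=x\neq0$. Suitable rescaled translates of $f$ by the centre of $M$ converge on $N^0$ to the constant function $x$. By Step 1, $1_{N^0}\otimes x\in V'$. The set of such $x$ is closed and $M$-stable, so it is all of $X$. Thus $V'\supset I_{\overline P}^G(X)$.

\emph{Step 3.} Let $f$ be killed by $\fn$. Every point outside $N$ is a $P$-translate of some $w\notin M$. The Taylor expansion of $f$ there is a functional on a conjugate of $\U(\fg)\otimes_{\U(\overline{\mathfrak p})}X'$, which vanishes on the image of $\fn\cap w^{-1}\overline\fn w$. By $(*)$ it is zero. So $f$ is locally constant and compactly supported on $N$. If $f$ is moreover a finite slope eigenvector, its support lies in $N^0$, because the Hecke operators contract supports. Then $f=1_{N^0}\otimes x$ with $x\in J_{B\cap M}(X)$.
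\end{proof}

\subsection{Dimension estimates for $\GL_2(L)$}
Let $H_1:=\SL_2(\co_L)\cap K_1$. Put $r=p^{-1/(p^k(p-1))}$ with $k$ large. The ring $\gr D_r(H_1)$ is a polynomial ring in $3d$ variables over $\gr E$ \cite{ST2}. The dimension of a $D_r(H_1)$-module means the dimension, relative to $\gr E$, of the support of its graded module.

The case $J=\emptyset$ of the next lemma is a case of Sorgdrager's theorem \cite{So}, and we use his idea of separating the terms in the symbol of a Casimir element. Part (2) rests on a Bernstein inequality in the spirit of \cite{AW}. See \cite{PD} for results on finite length.

\begin{lemma}\label{lem:dim}
Let $\pi$ be the space of analytic vectors of an admissible Banach representation of $H$, with a central character and trivial infinitesimal character.
\begin{enumerate}
\item A subquotient of $\pi'_r$ killed by the $\fs_\sigma$, $\sigma\in J$, has dimension at most $d-|J|$.
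\item A non-zero subquotient $Y$ of $\pi$ with $Y^\sigma=0$ for all $\sigma$ contains an irreducible closed subrepresentation.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cN$ be a lattice in the dual of the Banach representation, with reduction $\overline\cN$. Lift three terms of a filtered free resolution of $\overline\cN$ to a resolution of $\cN$. For $r$ close to $1$, the matrices have the same symbols as their reductions. Hence
\begin{equation}\label{eq:gr}\gr\pi'_r\cong\gr\overline\cN\otimes\gr E.\end{equation}

Index $\Sigma$ by $\Z/d$, compatibly with Frobenius. A geometric point of $\gr D_r(H_1)$ consists of vectors $\xi_i\in\mathfrak{sl}_2^*$, $i\in\Z/d$, and a value $\gamma\ne0$ of the symbol of $p^{-1}$. At our radius, the series $\log(1+b)$ has exactly two dominant terms, of degrees $p^k$ and $p^{k+1}$. Let $(\eta_i)$ be the $k$-th Frobenius twist of $(\xi_i)$. Then the symbols of the rescaled elements of the $i$-th factor of $\fs$ are the coordinates of
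\[\zeta_i:=\eta_i+\gamma\,\eta_{i-1}^{(p)} .\]
The Casimir elements show that each $\zeta_i$ is nilpotent on the support. By \eqref{eq:gr}, this holds for all $\gamma$. So $\eta_i$ and $\eta_{i-1}^{(p)}$ are nilpotent and orthogonal, hence proportional.

(1) If no $\eta_i$ vanishes, the lines which they span are rational over the residue field of $L$. The map $\eta\mapsto\zeta$ is finite, so the locus $\zeta_J=0$ has dimension at most $d-|J|$. Otherwise, the indices with $\eta_i\ne0$ form disjoint maximal intervals $[i,j]$. Each contributes $j-i+2$ to the dimension. We have $\zeta_i\neq0\neq\zeta_{j+1}$, and each condition $\zeta_l=0$ with $i<l\le j$ determines $\eta_l$. So on the locus $\zeta_J=0$, the interval contributes at most the number of elements of $[i,j+1]$ outside $J$.

(2) Extend scalars, and choose conjugates $\se_i$ of the standard nilpotent elements so that no two of their reductions, and no reduction and itself, are related by one of the first $d$ powers of Frobenius. We claim that the support is finite over the affine space with coordinates $\se_i(\zeta_i)$. We use the valuative criterion. If $\se_i(\zeta_i)$ is integral, then so is $\zeta_i$, unless its line reduces to the nilpotent line killed by $\se_i$. This happens for at most one index in each $[i,j+1]$, and for none if no $\eta_i$ vanishes. Solving for the $\eta_l$ from the two ends of each interval proves the claim.

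So $\pi'_r$ is finite over the closure $A$ of $E[\se_i]$, which is the algebra of a polydisc. A subquotient of dimension $<d$ has a non-zero annihilator in $A$. This ideal is stable under the $\ad\sh_i$, so it contains a monomial in the $\se_i$. The subquotient is then killed by the product over $\sigma$ of the augmentation ideals. Consequently every non-zero closed subrepresentation of $Y$ has dimension $d$.

By \eqref{eq:gr}, the number of subquotients of dimension $d$ in a chain of closed subrepresentations of $\pi$ is bounded. So there is a non-zero closed $Y_1\subset Y$ whose quotients by non-zero closed subrepresentations all have dimension $<d$. Let $X$ be the orthogonal complement of the largest submodule of $Y_1'$ of dimension $<d$ \cite[\S8]{ST2}. Then $X\ne0$, and $X$ lies in every non-zero closed subrepresentation of $Y_1$. So $X$ is irreducible.
\end{proof}

\end{document}
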